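\documentclass[reqno,12pt]{amsart}

\usepackage{amsmath, amssymb, amsthm}
\usepackage{hyperref}

\newtheorem{lemma}{Lemma}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem*{theoremA}{Theorem A}
\newtheorem*{theoremB}{Theorem B}
\theoremstyle{remark}
\newtheorem{remark}[lemma]{Remark}

\def\Re{\operatorname{Re}}
\def\Im{\operatorname{Im}}
\def\C{\mathbb{C}}
\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\A{\mathcal{A}}
\def\U{\mathcal{U}}
\def\bk{\mathbf{k}}
\renewcommand{\P}{\mathcal{P}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\supp}{supp}

\title[Zeros beyond Half the Entropy]{Zeros of the Ruelle Zeta Function beyond Half the Entropy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The Riemann hypothesis for a negatively curved surface predicts that only finitely many zeros of the Ruelle zeta function lie a fixed distance to the right of half the topological entropy. We show that it fails for a $C^2$-dense set of smooth metrics on every compact oriented surface of negative Euler characteristic, closed or with strictly convex boundary. The conjectured formula for the essential spectral gap of Pollicott--Ruelle resonances also fails densely. The zeros are produced by an exactly affine horseshoe built into the geodesic flow.
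\end{abstract}

\maketitle

\section{Introduction}

Let $(\Sigma,g)$ be a compact connected oriented surface of negative curvature and negative Euler characteristic, whose boundary is empty or strictly convex. Its Ruelle zeta function is the product over primitive closed geodesics
\begin{equation*}
\zeta_R(\lambda):=\prod_{\gamma^\#}\left(1-e^{-\lambda T_\gamma^\#}\right).
\end{equation*}
It converges when $\Re\lambda$ exceeds the topological entropy $h$, and it extends meromorphically to $\C$ \cite{GLP,DZ16,DG}.

For a closed hyperbolic surface the Selberg trace formula describes the zeros completely, and one would like to know how much of this description survives in variable curvature. The order of vanishing at the origin does survive, by the work of Dyatlov and Zworski \cite{DZ17} and, for surfaces with boundary, of Hadfield \cite{Had}. This article concerns the best known part of the description, the Riemann hypothesis: with finitely many exceptions, the zeros in $\Re\lambda>0$ lie on the line $\Re\lambda=h/2$.

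For a meromorphic function $\zeta$ set
\begin{equation*}
\sigma(\zeta):=\inf\{\sigma\in\R:\zeta\text{ has finitely many zeros in }\Re\lambda>\sigma\}.
\end{equation*}
Together with $\zeta_R$ we consider the dynamical determinant $\zeta_0$. Its zeros are the Pollicott--Ruelle resonances, which govern the decay of correlations. Write $\Pr$ for the topological pressure and $\psi^u$ for the unstable Jacobian. Square-root cancellation in sums over closed geodesics predicts
\begin{equation}\label{eq:conjecture}
\sigma(\zeta_R)=\tfrac12h,
\qquad
\sigma(\zeta_0)=\tfrac12\Pr(-2\psi^u).
\end{equation}
The prediction goes back to Dolgopyat and Pollicott \cite{DP}. Faure and Weich state it for generic hyperbolic systems \cite[Conjecture C.6]{FW}. Moy discusses it for a fixed Anosov manifold, and proves a low frequency version for random covers \cite{Moy}. For convex cocompact hyperbolic surfaces it is the conjecture of Jakobson and Naud \cite{JN}; see \cite{CD} for recent progress.

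For closed surfaces of variable curvature, the available estimates lie on either side of \eqref{eq:conjecture}. One always has $\sigma(\zeta_R)<h$ \cite{Dol,PS}, and $-\sigma(\zeta_0)$ is at least half the minimal expansion rate \cite{Tsu,NZ15}. There are infinitely many resonances in a sufficiently wide strip \cite{JZ,JT}, but the lower bounds so obtained fall well short of the conjectured line. We show that both formulas in \eqref{eq:conjecture} fail near every metric.

Call a metric \emph{admissible} if it is $C^\infty$, negatively curved, and makes the boundary strictly convex.

\begin{theoremA}
Let $\Sigma$ be a compact connected oriented surface of negative Euler characteristic, with or without boundary.
\begin{enumerate}
\item The admissible metrics with $\sigma(\zeta_R)>\frac12h$ are $C^2$-dense among admissible metrics.
\item So are the admissible metrics with $\sigma(\zeta_0)>\frac12\Pr(-2\psi^u)$.
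\item If $\Sigma$ is closed and $\varepsilon>0$, some admissible metric has $\sigma(\zeta_R)>(1-\varepsilon)h$.
\end{enumerate}
\end{theoremA}

In particular every closed hyperbolic surface is a $C^2$ limit of counterexamples, so no pinching hypothesis restores \eqref{eq:conjecture}. By (3), no fraction of the entropy less than one can replace $\frac12$. For the metrics in (1), the prime geodesic theorem does not have a square-root error, even after subtracting finitely many main terms. Indeed, if $\sum_{T_\gamma\le T}T_\gamma^\#$ were an exponential polynomial up to $O(e^{\sigma T})$, taking Laplace transforms would give $\sigma(\zeta_R)\le\sigma$.

Theorem A follows from a quantitative statement. For an invariant measure $\mu$ denote by $h_\mu$ its entropy and by $\Lambda_\mu$ its positive Lyapunov exponent. Denote by $\Lambda_\gamma$ the exponent of a closed geodesic $\gamma$.

\begin{theoremB}
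Let $g$ be a real-analytic admissible metric, $\mu$ the equilibrium state of a H\"older potential, $\gamma$ a closed geodesic, and $\varepsilon>0$. Every $C^2$ neighbourhood of $g$ contains an admissible metric with
\begin{equation*}
\sigma(\zeta_R)\ge\frac{h_\mu}{1+\Lambda_\mu/\Lambda_\gamma}-\varepsilon,
\qquad\text{and one with}\qquad
\sigma(\zeta_0)\ge\frac{h_\mu-2\Lambda_\mu}{1+\Lambda_\mu/\Lambda_\gamma}-\varepsilon.
\end{equation*}
\end{theoremB}

\begin{remark}
The metrics we construct are $C^\infty$, but we only claim that the perturbations are small in $C^2$. Thus \eqref{eq:conjecture} holds on no nonempty $C^2$-open set of metrics. We do not decide whether it holds for almost every metric, or on a $C^\infty$-residual set. Our examples say nothing about the conjecture of \cite{JN}, which concerns constant curvature.
\end{remark}

Here is the method. For linear models such as open baker's maps, orbits may interfere constructively at frequencies which are powers of the expansion factor \cite{NZ07,DJ}. We build such a model into the geodesic flow. Its orbits alternate between two kinds of motion. First they follow a $\mu$-typical segment for a long time $R$; this offers $e^{h_\mu R}$ choices and expands by $e^{\Lambda_\mu R}$. Then they wind along $\gamma$ until they have expanded by slightly more than the same factor again, which takes a time of about $R\Lambda_\mu/\Lambda_\gamma$. The entropy of the resulting horseshoe is the first number in Theorem~B. It is at most $h/2$ in constant curvature, and can be made larger as soon as the Lyapunov exponents vary.

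The winding makes the horseshoe very lacunary, and this has two consequences. Its geodesics do not cross inside certain thin boxes on the surface, so a Newton iteration can correct the metric there, scale after scale, until the horseshoe is exactly affine with integer data. And at a suitable sequence of frequencies, its contribution to the trace formula is the partition function of a weakly coupled spin system, which exhibits almost no cancellation.

The other closed geodesics are far more numerous and might cancel this contribution. We remove them by averaging over a family of metrics which lengthens all of them while fixing the horseshoe. Baire's theorem then gives a member of the family with infinitely many zeros.

\section{Notation}\label{sec:notation}

\subsection{Geometry}

Let $\pi:M\to\Sigma$ be the unit tangent bundle, $\varphi_t$ the geodesic flow and $\alpha$ the contact form. The reversal of a set $Y\subset M$ is written $-Y$, and $\pm Y:=Y\cup-Y$. Closed geodesics are oriented and are identified with closed orbits. If $\Phi(z)=\varphi_{t(z)}(z)$ is a holonomy between two surfaces transversal to the flow, then
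\begin{equation}\label{eq:exact}
\Phi^*\alpha-\alpha=dt.
\end{equation}

In Fermi coordinates $(u,y)$ along a geodesic, $g=J^2du^2+dy^2$ with $J(u,0)=1$ and $\partial_yJ(u,0)=0$. For any metric of the form $J^2du^2+dy^2$, the curvature is $\mathsf K=-\partial_y^2J/J$, and the geodesics which are graphs over $u$ solve
\begin{equation}\label{eq:hamilton}
y'=\frac{Jp}{\sqrt{1-p^2}},
\qquad
p'=\partial_yJ\,\sqrt{1-p^2}.
\end{equation}
On a transversal $\{u=\mathrm{const}\}$ we have $\alpha=p\,dy$. We use the maximum norm on $\R^2$ and $\C^2$.

\subsection{Dynamics}

We refer to \cite{FH} for the standard theory of hyperbolic flows. The trapped set $K\subset M$ is all of $M$ if $\Sigma$ is closed, and otherwise is a compact subset of the interior. It is a transitive locally maximal hyperbolic set of positive entropy. Its stable and unstable bundles are orientable and H\"older continuous; fix a H\"older exponent $\beta\in(0,1)$. The number of closed geodesics of length at most $L$ is $O(e^{CL})$.

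We take for $\psi^u$ the positive bounded solution of the Riccati equation $\psi'+\psi^2+\mathsf K=0$ along the orbits in $K$. Then $\Lambda_\mu=\int\psi^u\,d\mu$, and $\Lambda_\gamma$ is the mean of $\psi^u$ along $\gamma$. The linearised Poincar\'e map $\P_\gamma$ has eigenvalues $e^{\pm\Lambda_\gamma T_\gamma}$. Ruelle's inequality reads $h_\mu\le\Lambda_\mu$.

The pressure $\Pr(-q\psi^u)$ is the exponential growth rate of $\sum_{L\le T_\gamma\le L+1}e^{-q\Lambda_\gamma T_\gamma}$. It is continuous in the $C^2$ topology on metrics. Indeed, by structural stability corresponding closed geodesics of $C^2$-close metrics are uniformly close, and hence so are the curvatures and the Riccati solutions along them.

\section{Zeta functions and arithmetic horseshoes}\label{sec:zeta}

\subsection{Zeta functions}

For $k=0,1,2$ and $\Re\lambda\gg1$ set
\begin{equation*}
\log\zeta_k(\lambda):=-\sum_\gamma\frac{T_\gamma^\#\,e^{-\lambda T_\gamma}\tr\wedge^k\P_\gamma}{T_\gamma\,|\det(I-\P_\gamma)|},
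\end{equation*}
the sum running over all closed geodesics. These functions extend to entire functions. The order of vanishing $m_k(\lambda)$ of $\zeta_k$ is the multiplicity of $\lambda$ as a resonance on $k$-forms annihilated by the flow direction, and $\zeta_R=\zeta_1/(\zeta_0\zeta_2)$ \cite{DZ16,DG}. Since $\Pr(-\psi^u)\le0$, the function $\zeta_0=\zeta_2$ has no zeros in $\Re\lambda>0$. So $\zeta_R$ has no poles there.

We need the following local trace formula. It originates in \cite{JZ}; the version for open systems and vector bundles is \cite[Theorems 1.3 and 1.5, and Section 6]{JT}.

\begin{proposition}\label{prop:trace}
Let $g$ be admissible, $k\in\{0,1,2\}$ and $E>0$. The number of zeros of $\zeta_k$ with $\Re\lambda>-E$ and $|\lambda|\le r$ grows at most polynomially in $r$. As distributions on $u>0$,
\begin{equation*}
\sum_\gamma\frac{T_\gamma^\#\tr\wedge^k\P_\gamma}{|\det(I-\P_\gamma)|}\,\delta(u-T_\gamma)
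=\sum_{\Re\lambda>-E}m_k(\lambda)e^{\lambda u}+\mathcal E(u),
\end{equation*}
where $\mathcal E$ is a tempered distribution supported in $[0,\infty)$ whose Laplace transform is holomorphic and polynomially bounded in $\Re\lambda>1-E$.
\end{proposition}

\subsection{Arithmetic horseshoes}

\begin{definition}
A thin horseshoe with alphabet $\A$ is a compact invariant set $Y\subset M$, disjoint from $-Y$, with the following properties. Every orbit in $Y$ meets a compact set $Z\subset Y$ contained in a disc transversal to the flow. The first return map of $Z$ has continuous return time and is topologically conjugate to the full shift on the finite set $\A$. Finally, $Z$ has zero one-dimensional Hausdorff measure.
\end{definition}

A periodic sequence $\bk=(k_j)\in\A^{\Z/n\Z}$ then determines a closed geodesic $\gamma(\bk)$ in $Y$.

\begin{definition}\label{def:arithmetic}
Let $Q\ge3$ be an integer, $\tau>0$ and $0<\delta<\frac14$. An arithmetic family with data $(\A,Q,\tau,\delta)$ consists of admissible metrics $g_\kappa$ with thin horseshoes $Y_\kappa$ on the alphabet $\A$, indexed by $\kappa$ in an open interval, such that the following holds. For all $n$ and all $\bk\in\A^{\Z/n\Z}$, the map $\P_{\gamma(\bk)}$ has eigenvalues $Q^{\pm n}$, we have $|T_{\gamma(\bk)}-n\tau|\le\delta n\tau$, and
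\begin{equation}\label{eq:lengths}
T_{\gamma(\bk)}=n\kappa+\omega\sum_{j\in\Z/n\Z}\Big(e_{k_j}+\sum_{i\ge1}b_{k_j}a_{k_{j+i}}Q^{-i}\Big).
\end{equation}
Here $\omega>0$, $e_k\in\Z[1/Q]$ and the integers $a_k,b_k$ are independent of $\kappa$, and $|a_k|,|b_k|\le\sqrt Q/10$.
\end{definition}

No regularity of $g_\kappa$ in $\kappa$ is required. To treat both zeta functions at once, put $q=0$ if $\zeta=\zeta_R$ and $q=1$ if $\zeta=\zeta_0$. In Section~\ref{sec:zeros} we prove

\begin{proposition}\label{prop:zeros}
Let $\U$ be a $C^2$-open set of admissible metrics containing an arithmetic family with data $(\A,Q,\tau,\delta)$. Suppose that
\begin{equation*}
\sigma+2\delta|\sigma|<s:=\tau^{-1}\log\big(\tfrac12|\A|\,Q^{-q}\big).
\end{equation*}
Then for some metric in $\U$, the function $\zeta$ has infinitely many zeros or poles in $\Re\lambda>\sigma$.
\end{proposition}

In Sections~\ref{sec:construction} and~\ref{sec:analysis} we prove

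\begin{proposition}\label{prop:construction}
Let $g,\mu,\gamma$ be as in Theorem B and let $0<\delta<\frac14$. Every $C^2$ neighbourhood of $g$ contains an arithmetic family with data $(\A,Q,\tau,\delta)$ satisfying $\tau\ge1/\delta$ and
\begin{equation*}
\frac{\log|\A|}\tau\ge\frac{h_\mu}{1+\Lambda_\mu/\Lambda_\gamma}-\delta,
\qquad
\frac{\log Q}\tau\le\frac{2\Lambda_\mu}{1+\Lambda_\mu/\Lambda_\gamma}+\delta.
\end{equation*}
\end{proposition}

\subsection{Deduction of the theorems}

Theorem B follows from these two propositions by taking $\delta$ small. No poles occur, since $\zeta_0$ is entire, $h_\mu>0$, and $\zeta_R$ is holomorphic in $\Re\lambda>0$.

\begin{proof}[Proof of Theorem A]
Having two closed geodesics with different exponents is a $C^2$-open condition. It is also dense: near a point lying on only one of two closed geodesics, add to $J$ a small multiple of $y^2$ times a bump function. So it suffices to approximate a real-analytic metric $g$ with this property.

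For such a metric, $\psi^u$ is not cohomologous to a constant. Hence $t\mapsto\Pr(-t\psi^u)$ is strictly convex. Its derivative is $-\Lambda_{\mu_t}$, where $\mu_t$ is the equilibrium state of $-t\psi^u$. Thus $\Lambda_{\mu_{-1}}>\Lambda_{\mu_0}$ and $\Lambda_{\mu_3}<\Lambda_{\mu_2}$. As measures on closed orbits are dense among invariant measures, there are closed geodesics with $\Lambda_\gamma>\Lambda_{\mu_0}$ and $\Lambda_{\gamma'}<\Lambda_{\mu_2}$. Now $h_{\mu_0}=h>0$ and $h_{\mu_2}-2\Lambda_{\mu_2}=\Pr(-2\psi^u)<0$, so
\begin{equation*}
\frac{h_{\mu_0}}{1+\Lambda_{\mu_0}/\Lambda_\gamma}>\frac h2,
\qquad
\frac{h_{\mu_2}-2\Lambda_{\mu_2}}{1+\Lambda_{\mu_2}/\Lambda_{\gamma'}}>\frac{\Pr(-2\psi^u)}2.
\end{equation*}
Theorem B and the continuity of the pressure give (1) and (2).

For (3), take a simple closed geodesic $\gamma$ of a hyperbolic metric. In its collar replace $J=\cosh y$ by $\cosh y+f(y)$. We choose $f$ even, compactly supported and $C^1$-small, with $f(0)=0$, $f''(0)=\varepsilon^{-2}$ and $f''\ge-\varepsilon$. Let $g$ be a close real-analytic approximation of the result. Then $\Lambda_\gamma\ge1/\varepsilon$ and $\mathsf K\le-1+2\varepsilon$. Also $h\le1+\varepsilon$, since $g$ is $C^0$-close to the hyperbolic metric. The Liouville measure $\mu=\mu_1$ therefore has $1-2\varepsilon\le\Lambda_\mu=h_\mu\le1+\varepsilon$. Theorem B gives a metric with $\sigma(\zeta_R)\ge(1-C\varepsilon)h$.
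\end{proof}

\section{Production of zeros}\label{sec:zeros}

We prove Proposition~\ref{prop:zeros} by contradiction. So suppose that for every metric in $\U$, the function $\zeta$ has finitely many zeros and poles in $\Re\lambda>\sigma$.

Choose $\Psi\in C_c^\infty((1-2\delta,1+2\delta))$ equal to $1$ on $[1-\delta,1+\delta]$. Put $w_\gamma:=|\det(I-\P_\gamma)|^{-q}$ and
\begin{equation}\label{eq:F}
F(L,t):=\sum_\gamma\frac{T_\gamma^\#}{T_\gamma}\,w_\gamma\,\Psi(T_\gamma/L)\,e^{-itT_\gamma}.
\end{equation}
Set $\sigma':=\sigma+2\delta|\sigma|$ and $C_*:=2/(s-\sigma')$. We call a function $F(L,t)$ \emph{tame} if for some positive integers $N,C$,
\begin{equation}\label{eq:tame}
|F(L,t)|\le Ct^Ne^{\sigma'L}
\qquad\text{whenever }t\ge2\text{ and }1\le L\le C_*N\log t.
\end{equation}

\subsection{A trace estimate}

\begin{lemma}\label{lem:tame}
For every metric in $\U$, the sum \eqref{eq:F} is tame.
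\end{lemma}

\begin{proof}
Apply Proposition~\ref{prop:trace} with $E>2+|\sigma|$. For $\zeta_0$ take $k=0$. For $\zeta_R$ take the alternating sum over $k$; the coefficient of $e^{\lambda u}$ is then the order of $\zeta_R$ at $\lambda$. Pairing with $\phi(u):=u^{-1}\Psi(u/L)e^{-itu}$ gives $F(L,t)$ on the left. Integration by parts shows, for every $m$, for $L\ge1$ and for $\Re\lambda$ bounded, that
\begin{equation*}
\Big|\int\phi(u)e^{\lambda u}\,du\Big|\le C_m\,e^{L(\Re\lambda+2\delta|\Re\lambda|)}\,(1+|\Im\lambda-t|)^{-m}.
\end{equation*}
So the terms with $\Re\lambda\le\sigma$ contribute $O(t^Ne^{\sigma'L})$ for some $N$. The same holds for $\mathcal E$, by Laplace inversion along $\Re\lambda=\sigma$. The finitely many remaining terms contribute $O(t^{-m}e^{CL})$ for every $m$, which is negligible when $L=O(\log t)$.
\end{proof}

\subsection{Removing the other geodesics}

Fix $\kappa$, and write $g,Y$ for $g_\kappa,Y_\kappa$.

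\begin{lemma}\label{lem:isolation}
There is $c>0$ such that every closed geodesic not in $\pm Y$ has a point at distance at least $c$ from $\pi(Y)$.
\end{lemma}

\begin{proof}
Let $v\notin\pm Y$ and consider a short geodesic arc tangent to $v$. The vectors of $Y$ based on this arc are uniformly transversal to it, and each is of the form $\varphi_t(z)$ with $z\in Z$ and $t$ bounded. By the implicit function theorem, their base points are covered by finitely many Lipschitz images of subsets of $Z$. So they have zero length, and the arc is not contained in $\pi(Y)$.

Suppose the lemma fails along a sequence of closed geodesics. Any limit of their tangent vectors generates a geodesic contained in $\pi(Y)$, hence belongs to $\pm Y$. These closed orbits thus lie in arbitrarily small neighbourhoods of $Y$ or of $-Y$. But $Y$ is a hyperbolic set with local product structure, since sequences in a full shift may be spliced. It is therefore locally maximal, as is $-Y$. This is a contradiction.
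\end{proof}

Let $F_\kappa$ be the part of the sum \eqref{eq:F} for $g_\kappa$ which comes from closed geodesics in $\pm Y_\kappa$.

\begin{lemma}\label{lem:average}
The function $F_\kappa$ is tame.
\end{lemma}

\begin{proof}
Choose a smooth function $V\ge0$ on $\Sigma$ which vanishes exactly on $\pi(Y)$, and there to infinite order. Consider the metrics $e^{2\theta V}g$ for $0\le\theta\le\theta_0$; they belong to $\U$ if $\theta_0$ is small. Their closed geodesics are labelled by free homotopy classes. Those in $\pm Y$ do not move, and keep their lengths and weights.

The others depend smoothly on $\theta$, with
\begin{equation}\label{eq:derivatives}
|\partial_\theta^mT_\gamma|\le C_mT_\gamma,
\qquad
|\partial_\theta^mw_\gamma|\le C_mT_\gamma^m,
\qquad
\partial_\theta T_\gamma\ge c,
\end{equation}
uniformly in $\gamma$. To see this, use Fermi coordinates along $\gamma$. The perturbed geodesic is a periodic solution of a second order equation whose nonlinearity has derivatives bounded independently of $\gamma$. Its linearisation is $y''+\mathsf Ky$. By the maximum principle this has a uniformly bounded inverse from periodic $C^0$ functions to periodic $C^2$ functions. For $\theta_0$ small, the implicit function theorem therefore bounds all $\theta$-derivatives of the solution uniformly. The same applies to the Riccati equation, whose linearisation is $\partial_u+2\psi^u$. This proves the first two estimates. The third follows, after decreasing $\theta_0$, from Lemma~\ref{lem:isolation} and the formula $\partial_\theta T_\gamma=\int_\gamma V$.

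For fixed $N,C$, the set of $\theta$ for which \eqref{eq:tame} holds is closed. By Lemma~\ref{lem:tame} and Baire's theorem, one of these sets contains an interval. Average \eqref{eq:F} against a smooth probability density supported in that interval. The geodesics in $\pm Y$ give $F_\kappa$. By \eqref{eq:derivatives} and $m$ integrations by parts in $\theta$, each of the $O(e^{CL})$ others gives $O(t^{-m}L^{C_m})$. As $m$ is arbitrary and $L=O(\log t)$, they are negligible.
\end{proof}

\subsection{Constructive interference}

The following is a simple instance of the inductive method for zero-freeness of partition functions; see \cite{Bar}.

\begin{lemma}\label{lem:spin}
Let $(J_{jl})$ be a real $n\times n$ matrix whose absolute row and column sums are at most $\frac18$. Let $(a_j,b_j)$, $1\le j\le n$, be independent random variables taking finitely many values in $[-1,1]^2$. Then
\begin{equation*}
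\Big|\mathbb E\exp\Big(i\sum_{j,l}J_{jl}b_ja_l\Big)\Big|\ge2^{-n}.
\end{equation*}
\end{lemma}

\begin{proof}
For $I\subset\{1,\dots,n\}$, let $\mathcal Z_I$ be the expectation over the variables outside $I$, those in $I$ being fixed anywhere in $[-1,1]^2$. We show by downward induction on $|I|$ that $|\mathcal Z_I|\ge2^{|I|-n}$, and that each partial derivative of $\log\mathcal Z_I$ has modulus at most $\frac14$. This is clear for $|I|=n$.

Let $l\notin I$. By induction, as $(a_l,b_l)$ varies, $\mathcal Z_{I\cup\{l\}}$ stays in a sector of opening $1$. Hence $|\mathcal Z_I|\ge\frac12\mathbb E|\mathcal Z_{I\cup\{l\}}|$, which gives the first claim. It also shows that $\langle a_l\rangle:=\mathbb E(a_l\mathcal Z_{I\cup\{l\}})/\mathcal Z_I$ and the analogous $\langle b_l\rangle$ have modulus at most $2$. For $l\in I$ put $\langle a_l\rangle:=a_l$ and $\langle b_l\rangle:=b_l$. For $j\in I$ we have $\partial_{b_j}\log\mathcal Z_I=i\sum_lJ_{jl}\langle a_l\rangle$, and similarly for $\partial_{a_j}$. This gives the second claim.
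\end{proof}

By \eqref{eq:lengths}, $F_\kappa(L,t)$ is a smooth function of $\kappa$. Explicitly,
\begin{equation*}
F_\kappa(L,t)=\sum_{n\ge1}\frac2n\,(Q^n+Q^{-n}-2)^{-q}\sum_{\bk\in\A^{\Z/n\Z}}\Psi(T_{\gamma(\bk)}/L)\,e^{-itT_{\gamma(\bk)}}.
\end{equation*}
Lemma~\ref{lem:average} and a second use of Baire's theorem give an interval of values of $\kappa$ on which \eqref{eq:tame} holds for $F_\kappa$ with the same $N,C$. For a large integer $m$ put
\begin{equation*}
t:=2\pi Q^m/\omega,
\qquad
n:=\lfloor C_*N\tau^{-1}\log t\rfloor,
\qquad
L:=n\tau.
\end{equation*}
Average $e^{itn\kappa}F_\kappa(L,t)$ against a smooth probability density supported in the interval. The terms of period $n'\ne n$ have phase $t(n-n')\kappa$, so together they contribute $O(t^{-\infty})$.

For the terms of period $n$ we have $\Psi=1$. Modulo $2\pi$, the numbers $e_k$ and the terms with $i\le m$ drop out of \eqref{eq:lengths}, leaving
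\begin{equation*}
t\,(T_{\gamma(\bk)}-n\kappa)\equiv2\pi\sum_{j\in\Z/n\Z}\ \sum_{i\ge1}b_{k_j}a_{k_{j+m+i}}Q^{-i}.
\end{equation*}
Divide $a_k,b_k$ by $\sqrt Q/10$. The absolute row and column sums of this bilinear form become $2\pi Q/(100(Q-1))\le\frac18$. So Lemma~\ref{lem:spin} applies, with the $k_j$ uniformly distributed on $\A$, and gives
\begin{equation*}
\frac2n\,e^{sL}=\frac2n\,Q^{-qn}|\A|^n2^{-n}\le Ct^Ne^{\sigma'L}+O(t^{-\infty}).
\end{equation*}
However $t^N=O(e^{(s-\sigma')L/2})$, and $L$ is comparable to $\log t$. Letting $m\to\infty$ gives a contradiction, which proves Proposition~\ref{prop:zeros}.

\section{Construction of horseshoes}\label{sec:construction}

We now prove Proposition~\ref{prop:construction}. It suffices to obtain its conclusions with $O(\delta)$ in place of $\delta$, for $\delta$ small. We take a large parameter $R$ and set
\begin{equation*}
\eta:=e^{-\delta R}.
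\end{equation*}
Constants $c,C$ and implied constants are independent of $\delta$ and $R$. All statements are for $R$ sufficiently large in terms of $\delta$.

We may assume that $\gamma$ is primitive. Let $S$ be a small analytic disc transversal to the flow at a point of $\gamma$. By Moser's theorem on the convergence of the Birkhoff normal form at a hyperbolic fixed point \cite{Mos}, there are analytic coordinates $(x,\xi)$ on $S$ in which $d\alpha=d\xi\wedge dx$ and the Poincar\'e map is
\begin{equation*}
P(x,\xi)=\big(\nu e^{\Omega(x\xi)}x,\ \nu^{-1}e^{-\Omega(x\xi)}\xi\big),
\qquad
\nu:=e^{\Lambda_\gamma T_\gamma},
\end{equation*}
with $\Omega$ analytic and $\Omega(0)=0$. Write $\Delta_B(x,\xi):=(Bx,\xi/B)$. All holomorphic maps below are real at real points.

\subsection{Two analytic lemmas}

The following two results are proved in Section~\ref{sec:analysis}. The first describes the holonomy along a long orbit.

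\begin{lemma}\label{lem:passage}
Suppose an orbit leaves $\gamma$ through $(x_0,0)\in S$ and returns through $(0,\xi_0)\in S$, where $|x_0|,|\xi_0|\le\nu\eta$. Let $\Phi=(\Phi_1,\Phi_2)$ be the holonomy between these points and $B:=\partial_x\Phi_1(x_0,0)$. Then $B>1$, and for $|z|<c/B$,
\begin{equation*}
\Phi\big((x_0,0)+z\big)=(0,\xi_0)+H'\circ\Delta_B\circ H(z).
\end{equation*}
Here $H$ and $H'$ are area-preserving and holomorphic in $|z|<c/B$ and $|z|<2c$ respectively, and
\begin{equation*}
|H(z)-z|\le C(\eta^\beta+B|z|)|z|,
\qquad
|H'(z)-z|\le C(\eta^\beta+|z|)|z|.
\end{equation*}
\end{lemma}

The second allows us to prescribe the lengths of a lacunary family of disjoint geodesics. Take Fermi coordinates $(u,y)$, $0\le u\le l$, along a segment of a trapped geodesic, so that $g=J^2du^2+dy^2$. For $f$ small in $C^2$, put $g_f:=(J+f)^2du^2+dy^2$. Let $d_f(y_0,y_1)$ be the length of the $g_f$-geodesic near the segment which joins $(0,y_0)$ to $(l,y_1)$.

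\begin{lemma}\label{lem:realisation}
Given $l>0$ small and $C_0\ge1$, there are $C'$ and $\varepsilon_0>0$, independent of the segment, with the following property. Let $0<r\le\varepsilon\le\varepsilon_0$ and $\varepsilon^{-1}\le Q\le\varepsilon^{-C_0}$. Suppose we are given:
\begin{itemize}
\item[(a)] a function $\chi\in C_c^\infty((0,l);[0,1])$, equal to $1$ on a set of measure at least $l/2$, with $|\chi'|\le C_0r^{-1}$ and $|\chi''|\le C_0r^{-2}$;
\item[(b)] a function $D$, holomorphic on $\{z\in\C^2:|z|<r\}$, with $|D-d_0|\le\varepsilon r^2$;
\item[(c)] a compact set $W\subset\{z\in\R^2:|z|\le\varepsilon r\}$, such that the difference of any two distinct points has slope in $[C_0^{-1},C_0]$ and has norm in none of the intervals $Q^{-j}[\varepsilon r,r]$, $j\ge0$.
\end{itemize}
Then there is a $C^\infty$ function $f$, supported in $\supp\chi\times[-r,r]$ and satisfying $\|f\|_{C^2}\le C'\varepsilon$, such that $d_f-D$ vanishes to infinite order on $W$.
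\end{lemma}

\subsection{Homoclinic orbits}

\begin{lemma}\label{lem:homoclinic}
There is a set $\A$ of at least $e^{(h_\mu-C\delta)R}$ orbits homoclinic to $\gamma$ with the following properties. The orbit $k\in\A$ passes through $(x_k,0)$ and, a time $(1+O(\delta))R$ later, through $(0,\xi_k)$, where $\eta\le|x_k|,|\xi_k|<\nu\eta$. The factor $B_k$ of Lemma~\ref{lem:passage} satisfies $\log B_k=(\Lambda_\mu+O(\delta))R$. Moreover:
\begin{itemize}
\item[(i)] the orbit is at distance at least $\sqrt\eta$ from $\pm\gamma$, except while it lies in the local unstable or local stable manifold of $\gamma$;
\item[(ii)] $|x_k-x_{k'}|\le\eta^2$, $|\xi_k-\xi_{k'}|\le\eta^2$ and $B_k/B_{k'}=1+O(\eta)$;
\item[(iii)] $|x_k-x_{k'}|\ge c\eta/B_k$ and $|\xi_k-\xi_{k'}|\ge c\eta/B_k$ if $k\ne k'$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $U_\rho$ be the $\rho$-neighbourhood of $\pm\gamma$ in $M$. Since $\mu(\pm\gamma)=0$, we can fix $\rho$ small with $\mu(U_{3\rho})\le\delta^2$. The ergodic theorem and the Gibbs property give an $(R,4\rho)$-separated set of at least $e^{(h_\mu-\delta)R}$ vectors $v\in K$ with two properties: the orbit of $v$ spends a time at most $2\delta^2R$ in $U_{3\rho}$ during $[0,R]$, and the mean of $\psi^u$ along it is $\Lambda_\mu+O(\delta)$.

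By specification there is an orbit which stays within $\rho$ of $\varphi_t(v)$ for $t\in[0,R]$, and within $\rho$ of $\gamma$ for $t\notin[-t_0,R+t_0]$. Here $t_0$ is independent of $R$. Consider the maximal time intervals which this orbit spends in $U_{2\rho}$. The bounded ones have length at most $2\delta^2R+2t_0$. On the other hand, an orbit which comes within $\sqrt\eta$ of $\pm\gamma$ remains in $U_{2\rho}$ for a time at least $c\delta R$. For $\delta$ small, such an approach can therefore only occur in the two unbounded intervals. This is (i).

The unbounded intervals end within $O(\delta^2R)$ of $0$ and of $R$. The points $(x_k,0)$ and $(0,\xi_k)$ are passed within $O(\delta R)$ of these ends. This gives the estimates for the time and for $\log B_k$. Each homoclinic orbit arises from at most $O(R/\rho)$ vectors $v$, since by separation the corresponding parametrisations differ by time shifts of at least $\rho$. Property (ii) is obtained by keeping the largest of $O(R\eta^{-3})$ classes.

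For (iii), suppose that $0<|x_k-x_{k'}|<c\eta/B_k$. By Lemma~\ref{lem:passage}, the holonomy along the orbit $k$ sends $(x_{k'},0)$ to a point within $2c\eta$ of $(0,\xi_k)$ whose first coordinate is nonzero. This point belongs to the orbit $k'$, is at distance $O(\eta)$ from $\gamma$, and lies on neither axis. That contradicts (i). The claim for $\xi_k$ follows by reversing time.
\end{proof}

\subsection{The affine model}

Fix $k_*\in\A$. Choose $m$ so that $A:=\nu^m$ lies in $\eta^{-5}B_{k_*}[1,\nu)$, and put
\begin{equation*}
Q:=\lceil AB_{k_*}\rceil,
\qquad
B:=Q/A,
\qquad
r:=\eta^2/B.
\end{equation*}
Then $B/B_k=1+O(\eta)$ for all $k$. By Lemma~\ref{lem:homoclinic}, for $\delta$ small,
\begin{equation}\label{eq:sizes}
m=O(R),
\qquad
r\le\eta^3,
\qquad
A^{-1}=O(\eta^3r),
\qquad
|\A|=O(\eta B)=O(\eta^3/r).
\end{equation}
Round $x_k$ and $\xi_k$ to the nearest points $\hat x_k=\eta r\,a_k$ and $\hat\xi_k=\eta r\,b_k$ of $\eta r\Z$. Since $r^{-2}=O(\eta Q)$, the integers $a_k,b_k=O(1/r)$ satisfy the bound in Definition~\ref{def:arithmetic}. Properties (ii) and (iii) persist for $\hat x_k,\hat\xi_k$, with other constants.

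The model is the family of affine maps
\begin{equation*}
\mathcal R_k(x,\xi):=\big(Q(x-\hat x_k),\ \hat\xi_k/A+\xi/Q\big),
\end{equation*}
defined on the rectangles $\Pi_k:=\{|x-\hat x_k|\le2\nu\eta/Q,\ |\xi|\le2\nu\eta/A\}$. For $\bk\in\A^\Z$ let
\begin{equation*}
z(\bk):=\Big(\sum_{i\ge0}\hat x_{k_i}Q^{-i},\ \ A^{-1}\sum_{i\ge1}\hat\xi_{k_{-i}}Q^{1-i}\Big)\in\Pi_{k_0}.
\end{equation*}
By (ii) and (iii) this map is injective. It conjugates the shift to the maps $\mathcal R_k$.

We compare the model with the flow. Write $P^m=\Theta\circ\Delta_A$, where
\begin{equation*}
\Theta(x,\xi):=\big(e^{m\Omega(x\xi)}x,\ e^{-m\Omega(x\xi)}\xi\big).
\end{equation*}
For $x=O(\eta)$ and $\xi=O(r)$ we have $\Theta=\mathrm{id}+O(R\eta^2r)$. Let $\Phi_k,H_k,H_k'$ be given by Lemma~\ref{lem:passage} for the orbit $k$, and define
\begin{align*}
G_k^+(z)&:=(x_k,0)+H_k^{-1}\circ\Delta_{B/B_k}\big(\Theta^{-1}(z)-(\hat x_k,0)\big),\\
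G_k^-(z)&:=(0,\hat\xi_k)+(H_k')^{-1}\big(z-(0,\xi_k)\big).
\end{align*}
These maps are area-preserving. For any fixed $C_1$, they are holomorphic within distance $C_1r$ of $(x_k,0)$ and $(0,\xi_k)$ respectively, where they satisfy
\begin{equation}\label{eq:kick}
G_k^\pm=\mathrm{id}+O(\eta^\beta r).
\end{equation}
Substitution gives
\begin{equation}\label{eq:conjugacy}
P^m\circ G_k^-\circ\Phi_k\circ G_k^+\circ\Theta=\Theta\circ\mathcal R_k
\qquad\text{on }\Pi_k.
\end{equation}

We shall realise the corrections $G_k^\pm$ by changing the metric. Fix $l>0$ small in terms of $g$ and $S$. The \emph{core} of the box $(k,+)$, respectively $(k,-)$, is the geodesic segment traced by the orbit $k$ between the times $l$ and $2l$ after it passes through $(x_k,0)$, respectively $(0,\xi_k)$. The \emph{box} itself is $\{0\le u\le l,\ |y|\le r\}$ in Fermi coordinates along the core. We prescribe that a geodesic which crossed $S$ at $z$ leaves the box as the $g$-geodesic which crossed $S$ at $G_k^\pm(z)$.

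By \eqref{eq:conjugacy}, each $\bk\in\A^\Z$ then gives an \emph{ideal orbit} through $\Theta(z(\bk))$, which visits the boxes $(k_j,+)$ and $(k_j,-)$ in turn. We call \emph{rays} the $g$-geodesic segments which the ideal orbits follow between consecutive boxes, prolonged through the boxes at their two ends. There are two kinds.
\begin{itemize}
\item A ray from $(k,+)$ to $(k,-)$ is within $O(r)$ of the orbit $k$ at both ends. By convexity it is so throughout.
\item A ray from $(k,-)$ to $(k',+)$ winds along $\gamma$. It crosses $S$ at the points
\begin{equation}\label{eq:winding}
\big(\nu^{j-m}x_{k'},\ \nu^{-j}\xi_k\big)+O(r),
\qquad
0\le j\le m.
\end{equation}
\end{itemize}

\subsection{Room for the perturbation}

Rays cross a given box many times besides their scheduled visits. The perturbation must avoid these crossings.

\begin{lemma}\label{lem:room}
For each box there is a function $\chi$ as in Lemma~\ref{lem:realisation}(a), with $C_0$ independent of $R$, such that $\supp\chi\times[-r,r]$ meets no other box, and meets the rays only during their scheduled visits to this box.
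\end{lemma}

\begin{proof}
We treat the box $(k,+)$; the other case is symmetric. We first show that any unscheduled passage of a ray within $O(r)$ of the core makes an angle at least $c\eta$ with it, modulo $\pi$.

Otherwise the ray, or its reversal, crosses $S$ within $O(c\eta)$ of $(x_k,0)$, at most a time $3l$ earlier. By (i) the rays stay at distance at least $\sqrt\eta/2$ from $-\gamma$, so it is the ray itself. By (i) again, the crossing point is of the form \eqref{eq:winding}, or is within $O(r)$ of some $(\nu^ix_{k'},0)$ or $(0,\nu^i\xi_{k'})$. By (ii), for $c$ small its first coordinate must be $x_{k'}+O(r)$. So the passage is a scheduled visit to the box $(k',+)$. The cores of $(k,+)$ and $(k',+)$ both lie on the local unstable manifold of $\gamma$, on which $\pi$ is a local diffeomorphism. If $k'\ne k$, then by (iii) they are at distance at least $c\eta/B=cr/\eta$. Hence $k'=k$, as claimed.

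Next, cut the rays into $O(R)$ successive pieces of bounded length. At each step, the initial vectors of the pieces are covered either by $|\A|$ balls of radius $O(r)$, or by one ball of radius $O(\eta^3)$. This is clear for rays of the first kind. For the second kind, cut at the points \eqref{eq:winding}. If $\nu^{j-m}$ and $\nu^{-j}$ are both at most $\eta^3$, one ball suffices. Otherwise, as their product is $1/A$, one of them is $O(r)$ by \eqref{eq:sizes}, and $|\A|$ balls suffice. By \eqref{eq:sizes}, the radii of all these balls sum to $O(R\eta^3)$. We take each radius to be at least $r$.

The pieces issuing from a ball of radius $\rho$ stay within $O(\rho)$ of a single geodesic segment. By the bound on the angle, their unscheduled passages through $\{|y|\le3r\}$ take place over $O(1)$ intervals of values of $u$, each of length $O(\rho/\eta)$. Enlarge each interval by $5r$ on both sides. The enlarged intervals also account for the other boxes, each of which lies within $2r$ of a ray. Their total length is $O(R\eta^2)$, which tends to zero. We obtain $\chi$ by mollifying, at the scale $r$, the indicator function of the set of points of $[2r,l-2r]$ at distance at least $2r$ from these intervals.
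\end{proof}

\subsection{The metric}

We apply Lemma~\ref{lem:realisation} in each box with $\varepsilon:=\eta^{\beta/2}$. The condition on $Q$ holds with $C_0$ depending on $\delta$, and (a) is provided by Lemma~\ref{lem:room}. We check (b) and (c) for the box $(k,+)$.

For $z$ within $C_1r$ of $(x_k,0)$, let $(y_0,p_0)$ be the data at $u=0$ of the geodesic through $\Theta(z)$. Let $(y_1,p_1)$ be the data at $u=l$ of the geodesic through $G_k^+(\Theta(z))$. By \eqref{eq:kick},
\begin{equation}\label{eq:dirichlet}
(y_0,y_1)=\mathcal L\big(z-(x_k,0)\big)+O(\eta^\beta r).
\end{equation}
Here $\mathcal L$ is the fixed invertible linear map which sends $\partial_x$ and $\partial_\xi$ to the boundary values of the unstable and stable Jacobi fields on the corresponding segment of $\gamma$. These fields do not vanish, so both image vectors have positive slope. By Cauchy's estimates, on a slightly smaller domain the derivative of \eqref{eq:dirichlet} is $\mathcal L+O(\eta^\beta)$.

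For $C_1$ large we may thus use $(y_0,y_1)$ as holomorphic coordinates in $|(y_0,y_1)|<r$. The form $p_1dy_1-p_0dy_0$ is closed, since $G_k^+$ preserves area, and it differs from the differential of $d_0$ by $O(\eta^\beta r)$. So it has a primitive $D$ with $D-d_0=O(\eta^\beta r^2)$. This gives (b), and leaves us free to add to $D$ any constant of size at most $\eta^\beta r^2$.

Let $W$ be the image under \eqref{eq:dirichlet} of $\{z(\bk):k_0=k\}$. It lies within $O(\eta^\beta r)$ of the origin. Let $(\delta x,\delta\xi)$ be the difference of two such points $z(\bk)$. Look at the first future index and the first past index at which the two sequences differ. By (ii) and (iii), each component either vanishes or satisfies
\begin{equation*}
|\delta x|\in\bigcup_{j\ge0}Q^{-j}\Big[\frac{c\eta}{BQ},\frac{C\eta^2}Q\Big],
\qquad
|\delta\xi|\in\bigcup_{j\ge0}Q^{-j}\Big[\frac{c\eta}Q,\frac{C\eta^2}A\Big].
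\end{equation*}
Any two of these intervals are separated by a factor at least $c/\eta$. So the difference makes an angle $O(\eta)$ with one of the axes, and the slope condition in (c) follows. Moreover none of these intervals meets $Q^{-j}[C\eta^5r,cr/\eta]$ for any $j\ge0$, which gives the condition on norms.

For the box $(k,-)$, parametrise the ideal orbits by their outgoing data $\Delta_A^{-1}z(\bk)$, where $k_{-1}=k$. This is a set of the same form with $x$ and $\xi$ exchanged, so the same argument applies.

The perturbations given by Lemma~\ref{lem:realisation} have disjoint supports, by Lemma~\ref{lem:room}. Together they define a smooth metric which tends to $g$ in $C^2$ as $R\to\infty$. The first derivatives of $d_f$ give the momenta of a geodesic at the two ends of the box, and they agree with those of $D$ on $W$. Outside their scheduled visits, the ideal orbits do not meet the perturbation. So they are geodesics of the new metric, with lengths inside the boxes given by the functions $D$. As the second derivatives agree as well, \eqref{eq:conjugacy} shows that the orbits of period $n$ have multipliers $Q^{\pm n}$.

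Let $Y$ be the union of these orbits, and $Z:=\Theta(z(\A^\Z))$. The proof of Lemma~\ref{lem:room} shows that the first return map of $Z$ is the shift. It also shows that $Y$ avoids $-Z$, so $Y$ is disjoint from $-Y$. For every $n$, the set $Z$ is covered by $|\A|^{2n}$ sets of diameter $O(Q^{-n})$, and $|\A|^2<Q$ by \eqref{eq:sizes}. Hence $Y$ is a thin horseshoe.

\subsection{Lengths}

Let $t_k$ be the ideal return time on $\Pi_k$: we add the $g$-lengths outside the two boxes and the values of $D$ inside them. This function is defined on the whole rectangle, and on $Z$ it gives the true return time. Since $\Theta$ preserves area, $\Theta^*\alpha=\xi\,dx+d\phi$ for some function $\phi$ on a convex set containing all the rectangles and their images. By \eqref{eq:exact}, \eqref{eq:conjugacy} and the definition of $D$,
\begin{equation*}
dt_k=\mathcal R_k^*(\xi\,dx+d\phi)-(\xi\,dx+d\phi)=B\hat\xi_k\,dx+d(\phi\circ\mathcal R_k-\phi).
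\end{equation*}
So $t_k=c_k+B\hat\xi_k(x-\hat x_k)+\phi\circ\mathcal R_k-\phi$ for a constant $c_k$. Summing over a periodic orbit gives
\begin{equation*}
T_{\gamma(\bk)}=\sum_jc_{k_j}+\omega\sum_j\sum_{i\ge1}b_{k_j}a_{k_{j+i}}Q^{-i},
\qquad
\omega:=B\eta^2r^2.
\end{equation*}
The free constant in the box $(k,+)$ lets us move $c_k$ in an interval, and $\omega\Z[1/Q]$ is dense in $\R$. Hence there are $e_k\in\Z[1/Q]$ such that, for every sufficiently small $\kappa$, we can arrange $c_k=\kappa+\omega e_k$ for all $k$. Call the resulting metric $g_\kappa$. Then \eqref{eq:lengths} holds.

Finally put $\tau:=(1+\Lambda_\mu/\Lambda_\gamma)R$. Every return time equals $(1+O(\delta))R+mT_\gamma=(1+O(\delta))\tau$. Also $\log Q=(2\Lambda_\mu+O(\delta))R$ and $\log|\A|\ge(h_\mu-C\delta)R$. This proves Proposition~\ref{prop:construction}.

\section{The remaining analysis}\label{sec:analysis}

\subsection{Proof of Lemma~\ref{lem:passage}}

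Along the orbit choose transversal discs $S_0=S,S_1,\dots,S_n=S$, separated by times between $t_1$ and $2t_1$ for a fixed large $t_1$. On each, choose analytic area-preserving coordinates centred on the orbit, with axes tangent to the unstable and stable directions. As $g$ is analytic and $K$ is compact, this can be done with uniform bounds. At the two ends we use the coordinates of $S$, translated and composed with a linear shear. By H\"older continuity of the splitting, the two shears are $\mathrm{id}+O(\eta^\beta)$, and we absorb them into $H$ and $H'$.

The successive holonomies are holomorphic on a fixed polydisc and have the form $\Delta_{\nu_i}(z)+O(|z|^2)$. Here $\nu_i\ge4$ and $\prod\nu_i=B$; the $\nu_i$ can be taken positive because the unstable bundle is orientable.

Given small $\xi,x'\in\C$, we seek an orbit $z_i=(x_i,\xi_i)$ with initial stable coordinate $\xi$ and final unstable coordinate $x'$. Solving for $\xi_i$ forwards and for $x_i$ backwards is a contraction for the norm $\max_i|z_i|/(2^{-i}+2^{i-n})$. So there is a solution, holomorphic in $(\xi,x')$, with
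\begin{equation*}
\sum_i|z_i|\le C(|\xi|+|x'|).
\end{equation*}
Write $X(\xi,x')$ for its initial unstable coordinate and $\Xi(\xi,x')$ for its final stable coordinate.

A variation of the orbit with $\xi$ fixed stays in the cone $|\delta\xi_i|\le|\delta x_i|$. Hence $\delta x_{i+1}=\nu_i(1+O(|z_i|))\delta x_i$. Multiplying these relations, and arguing in the same way backwards, we find
\begin{equation*}
\partial_{x'}X,\ \partial_\xi\Xi=B^{-1}\big(1+O(|\xi|+|x'|)\big).
\end{equation*}
By the choice of axes, $X(\xi,0)=O(|\xi|^2)$ and $\Xi(0,x')=O(|x'|^2)$.

Let $H'(x',\xi'):=(x',\xi'+\Xi(0,x'))$, and define $H$ by the required identity. Both maps preserve area. With $x'=Bw$, the map $H$ sends
\begin{equation*}
\big(X(\xi,Bw),\ \xi\big)
\qquad\text{to}\qquad
\big(w,\ B\,\Xi(\xi,Bw)-B\,\Xi(0,Bw)\big).
\end{equation*}
Both points equal $(w,\xi)+O(B|(w,\xi)|^2)$. The inverse function theorem completes the proof. \qed

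\subsection{Proof of Lemma~\ref{lem:realisation}}

The proof is a Newton iteration in the spirit of KAM theory, localised at each step as in Whitney's extension theorem. Each step loses a constant factor in the radius of analyticity, and the gaps of $W$ pay for the loss. Constants may now depend on $g$, $l$ and $C_0$, and $\varepsilon_0$ is chosen last.

\subsubsection*{Jacobi fields}
Suppose $\|f\|_{C^2}=O(\varepsilon)$. For $y,p=O(r)$, the Jacobian matrix of the system \eqref{eq:hamilton} for $g_f$ is within $O(\varepsilon)$ of that of the Jacobi equation along the core. Given a $g_f$-geodesic $y_*(u)$ in this region, let $j_0,j_1$ be the $y$-components of the solutions of the linearised system with boundary values $(1,0)$ and $(0,1)$. Put
\begin{equation*}
\varsigma:=j_0+j_1,
\qquad
v:=j_1/\varsigma.
\end{equation*}
As the curvature is negative, $|j_0|+|j_1|\le2$, $\varsigma\ge c$, and $v:[0,l]\to[0,1]$ satisfies $c\le v'\le C$.

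The difference of two geodesics also solves a linear system within $O(\varepsilon)$ of the Jacobi equation. So, by the slope condition, the geodesics with endpoints $z,z'\in W$ stay at distance at least $c|z-z'|$ from one another for all $u\in[0,l]$.

\subsubsection*{The linear problem}
Let $\rho:=\sqrt{1-p_*^2}$, where $p_*$ is the momentum of $y_*$. Let $E(z)$ be holomorphic and bounded by $e$ in $|z|<r'/4$. We look for a function $\phi(u,y)$ with
\begin{equation}\label{eq:linear}
\int_0^l\phi(u,y_*+j_0z_0+j_1z_1)\,\rho\,du=E(z_0,z_1).
\end{equation}
Expand $E=\sum_{0\le i\le k}E_{k,i}\,z_0^{k-i}(z_1-z_0)^i$; Cauchy's estimates give $|E_{k,i}|\le e(8/r')^k$. Take
\begin{equation}\label{eq:ansatz}
\phi(u,y):=\chi(u)\sum_{k\ge0}P_k(v(u))\Big(\frac{y-y_*(u)}{\varsigma(u)}\Big)^k,
\end{equation}
where $P_k$ is the polynomial of degree at most $k$ determined by
\begin{equation*}
\int_0^l\chi\rho\,P_k(v)\,v^i\,du=\binom ki^{-1}E_{k,i},
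\qquad
0\le i\le k.
\end{equation*}
Since $(j_0z_0+j_1z_1)/\varsigma=z_0+v(z_1-z_0)$, this solves \eqref{eq:linear} term by term.

By (a) and the Remez inequality, for a polynomial $P$ of degree at most $k$ the integral $\int\chi\rho P(v)^2du$ is at least $C^{-k-1}$ times the sum of the squares of its coefficients. So the inverse of the Gram matrix has norm at most $C^{k+1}$, and the coefficients of $P_k$ are at most $e\,C^{k+1}(r')^{-k}$. Therefore there is a constant $\theta_1>0$ such that \eqref{eq:ansatz} converges for complex $|y-y_*|\le2\theta_1r'$, and
\begin{equation}\label{eq:phi}
|\partial_y^i\phi|\le C_i\,e\,(r')^{-i}
\qquad\text{for }|y-y_*|\le\theta_1r'.
\end{equation}
We decrease $\theta_1$ so that geodesics with endpoints $z,z'\in W$ stay more than $2\theta_1|z-z'|$ apart.

\subsubsection*{The scales}
Put $\theta:=\theta_1/20$ and fix an integer $N\ge12C_0$. For $n=jN+i$ with $0\le i<N$, define
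\begin{equation*}
r_n:=\theta^iQ^{-j}r,
\qquad
e_0:=\varepsilon r^2,
\qquad
e_{n+1}:=\sqrt\varepsilon\,(r_n/r)\,e_n.
\end{equation*}
The bounds on $Q$ give $r_{n+1}\le\theta r_n$ and $r_n\ge(\theta\varepsilon^{1/12})^nr$. Consequently
\begin{equation}\label{eq:decay}
e_nr_n^{-3}\le2^{-n}\varepsilon/r,
\qquad
e_n\le\theta^{n(n-1)/2}.
\end{equation}
In particular $\sum_ne_nr_n^{-i}<\infty$ for every $i$.

By (c), the relation $|z-z'|<\varepsilon Q^{-j}r$ is an equivalence relation on $W$. We call its classes the \emph{clusters} at step $n$. They have diameter at most $\sqrt\varepsilon\,r_n$ and are at least $r_n$ apart.

\subsubsection*{The iteration}
We construct smooth functions $f_n$ with the required support and with $\|f_n\|_{C^2}\le C\varepsilon$, which satisfy the following for every $z\in W$. Let $y_z$ be the $g_{f_n}$-geodesic with endpoints $z$.
\begin{itemize}
\item The function $f_n(u,\cdot)$ is holomorphic in $|y-y_z(u)|<r_n$. There, its $y$-derivatives of order at most $2$ are bounded by $C\varepsilon$, and its third is bounded by $C\varepsilon/r$.
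\item The function $d_{f_n}-D$ is holomorphic and bounded by $e_n$ within distance $r_n/4$ of $z$.
\end{itemize}
Start with $f_0:=0$. Given $f_n$, choose a point $z_*$ in each cluster, with geodesic $y_*$. Solve \eqref{eq:linear} with $E(z):=(D-d_{f_n})(z_*+z)$, $r':=r_n$ and $e:=e_n$. Multiply $\phi$ by a fixed cutoff function of $(y-y_*(u))/(\theta_1r_n)$, equal to $1$ on $[-\frac12,\frac12]$ and supported in $(-1,1)$. The corrections for different clusters have disjoint supports. Add them all to $f_n$ to obtain $f_{n+1}$.

The functions $y_*,j_0,j_1$ are bounded in $C^2$, because $f_n$ is. Together with (a), this gives $\|f_{n+1}-f_n\|_{C^2}\le Ce_nr_n^{-2}$. By \eqref{eq:phi} and \eqref{eq:decay}, the increments of this norm and of the $y$-derivatives are summable, so the stated bounds on $f_n$ are preserved.

We estimate the new error. Consider \eqref{eq:hamilton} for the metrics $g_{f_n+s\phi}$, $0\le s\le1$, in the complex region $|y-y_*|<\theta_1r_n/2$, $p-p_*=O(r_n)$. The vector field differs from the affine approximation of that of $g_{f_n}$ along $(y_*,p_*)$ by
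\begin{equation*}
O\big((\varepsilon/r)r_n^2+e_n/r_n\big)=O(\varepsilon r_n^2/r),
\end{equation*}
and this difference has Lipschitz constant $O(\varepsilon r_n/r)$. Let $z\in\C^2$ with $|z|<\theta_1r_n/10$. The contraction principle gives a solution with endpoints $z_*+z$, holomorphic in $z$, and
\begin{equation*}
y=y_*+j_0z_0+j_1z_1+O(\varepsilon r_n^2/r),
\qquad
p=p_*+O(r_n).
\end{equation*}
The first variation formula, followed by \eqref{eq:linear} and \eqref{eq:phi}, yields
\begin{equation*}
\partial_s\,d_{f_n+s\phi}(z_*+z)=\int_0^l\phi(u,y)\sqrt{1-p^2}\,du=E(z)+O\big(\varepsilon(r_n/r)e_n\big).
\end{equation*}
Integrating in $s$, we get $|d_{f_{n+1}}-D|\le e_{n+1}$ within distance $\theta_1r_n/10$ of $z_*$. The points of the cluster are within $\sqrt\varepsilon\,r_n$ of $z_*$, and their new geodesics are within $O(\sqrt\varepsilon\,r_n)$ of $y_*$. Since $r_{n+1}\le\theta_1r_n/20$, both inductive hypotheses hold at step $n+1$.

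\subsubsection*{Smoothness}
We show by induction on $i$ that $\partial_u^i\partial_y^kf_n$ converges uniformly for every $k$. Suppose this is known for all orders of $u$-differentiation less than $i$. Then \eqref{eq:hamilton} and its linearisation bound $y_*,j_0,j_1$ in $C^i$, uniformly in $n$ and in the cluster. Differentiating \eqref{eq:ansatz} and the cutoff, we get
\begin{equation*}
|\partial_u^i\partial_y^k(f_{n+1}-f_n)|\le C_{i,k}\,e_nr_n^{-i-k},
\end{equation*}
where $C_{i,k}$ may depend on all the data but not on $n$. This is summable by \eqref{eq:decay}.

So $f_n$ converges in $C^\infty$ to a function $f$ with the required support and $C^2$ norm, and $d_{f_n}\to d_f$ in $C^\infty$ near $W$. By Cauchy's estimates, the derivatives of order $i$ of $d_{f_n}-D$ are $O(e_nr_n^{-i})$ on $W$. Hence $d_f-D$ vanishes there to infinite order. \qed

\end{document}
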